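\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}{Example}
\newtheorem{rem}{Remark}

\title{An inequality for products of subspaces and its application to affine-invariant codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an inequality of Pl\"unnecke type for pointwise products of spaces of
functions on a finite set. It implies that every affine-invariant linear code
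of length $n=p^m$, with rate bounded away from one, has minimum distance at
least $n^{(1-o(1))/\log_2 m}$ as $m$ tends to infinity. Earlier general bounds
were logarithmic in $n$, and lifted codes show that our exponent is correct up
to a factor of order $\log\log m$. In particular, affine-invariant linear codes
of constant rate cannot be tested with polylogarithmically many queries. We also
find the exact least dimension of an affine-invariant code of length $q^2$ and
distance at most $q$.

\medskip
\noindent{\bf R\'esum\'e.} Nous d\'emontrons une in\'egalit\'e de type
Pl\"unnecke pour les produits d'espaces de fonctions sur un ensemble fini. Il en
r\'esulte que tout code lin\'eaire affine-invariant de longueur $n=p^m$, dont le
rendement reste \'eloign\'e de $1$, a une distance minimale au moins \'egale \`a
$n^{(1-o(1))/\log_2 m}$. Cet exposant est optimal \`a un facteur d'ordre
$\log\log m$ pr\`es. Nous d\'eterminons aussi la plus petite dimension d'un tel
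code de longueur $q^2$ et de distance au plus $q$.
\end{abstract}

\noindent{\bf AMS subject classifications:} Primary 94B65; secondary 94B15, 11B30, 05B05.

\noindent{\bf Keywords:} affine-invariant code, minimum distance, locally
testable code, Pl\"unnecke inequality, Harris inequality.

\section{Introduction}

The systematic study of affine-invariant codes goes back to Kasami, Lin and
Peterson \cite{KLP}. Let $K$ be the field with $n=p^m$ elements, where $p$ is
prime, and let $F$ be a field of characteristic $p$. A linear code
$C\subset F^K$ is affine-invariant when it is stable under all the substitutions
$$f(x)\longmapsto f(\lambda x+\mu)\;,\qquad \lambda\in K^*,\ \mu\in K\;.$$
Reed--Muller codes, full-length Reed--Solomon codes and extended primitive
narrow-sense BCH codes belong to this class, which is closed under duality. The
rate of $C$ is $\dim C/n$, and its minimum distance is the least number of
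nonzero values of a nonzero word. The question we address is the following: how
small can the minimum distance be, if the rate stays away from one? In dual
form, how short can a parity check of an affine-invariant code of constant rate
be?

The dual form became important with the work of Kaufman and Sudan \cite{KS}, who
showed that an affine-invariant code defined by the orbit of one short parity
check is locally testable. This raised the hope of finding, in this class,
locally testable codes of much better rate than Reed--Muller codes. Ben-Sasson
and Sudan \cite{BS} ruled this out for checks of bounded weight: in the binary
case, a check of weight $s$ forces the dimension to be at most $m^{s+O(1)}$.
Bhattacharyya and Gopi \cite{BG} obtained analogous bounds for nonlinear codes
with a bounded number of queries, and Guruswami, Sudan, Velingker and Wang
\cite{GSVW} studied the opposite regime, where the number of queries is linear
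in $n$. At constant rate, the bound of \cite{BS} only says that $s$ is at least
of order $\log n/\log\log n$. The general bounds for locally decodable codes,
starting with that of Katz and Trevisan \cite{KT}, also stop at logarithmic
order, and we know of no better estimate valid for all affine-invariant codes. On
the side of constructions, Guo, Kopparty and Sudan \cite{GKS} showed that lifted
codes reach rate close to one with checks of weight $n^\delta$, for any
$\delta>0$. Their argument tolerates $\delta$ of order $\log\log m/\log m$. The
whole range between $\log n$ and $n^{\log\log m/\log m}$ was thus left open.
Without the symmetry, constant rate and a bounded number of queries are known to
be compatible \cite{DELLM,PK}.

Theorem \ref{theomain} below shows that the truth lies at the upper end of this
range. If the rate of a nonzero affine-invariant code is at most $1-\eps$, then
its minimum distance satisfies
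$$d\geq p^{-1}\,n^{1/\log_2(8m/\eps)}\;,$$
whatever the characteristic and the alphabet. Together with lifted codes, this
identifies the smallest possible distance, for fixed $p$ and $\eps$, as
$n^{(\log m)^{-1+o(1)}}$ along an infinite sequence of lengths. A factor of
order $\log\log m$ remains between the two exponents, and we have not been able
to remove it. The same theorem bounds the dimension of every subcode with small
support. At distance $\sqrt n$ it is exact: the code spanned by the lines of the
affine plane has the least possible dimension.

As in \cite{BS}, we start from the fact that an affine-invariant code is spanned
by monomials. A word $w$ of small weight then gives a lower bound on the rate,
namely the probability, for a uniform exponent $e$, that one of the power sums
$\sum_x w(x)x^a$ is nonzero, where $a$ is dominated by $e$ digit by digit. We cut
the digits of $e$ into independent blocks, and let each block multiply a space of
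functions on the support of $w$ by a random subspace. The point is that a
suitable notion of density is replaced, on average, by at least its square root
at each step. The proof of this fact rests on a lemma of Petridis \cite{Pet},
whose transposition from cardinalities to dimensions is due to Lecouvey
\cite{Lec} (see also Beck and Lecouvey \cite{BL}). That lemma, the description by
monomials and the estimates for lifted codes are not new. We include their short
proofs so that the paper can be checked on its own.

Section \ref{sec:density} contains the inequality on densities, first for two
fixed factors and then for a random one. It is iterated in Section
\ref{sec:several}, where we also examine the example of a subfield. The
consequences for codes are drawn in Section \ref{sec:codes}.

\paragraph{Notation}
Throughout, $\Omega$ is an algebraically closed field of characteristic $p$. For
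a finite nonempty set $S$, the space $\Omega^S$ is an algebra for pointwise
operations. If $U$ and $V$ are subspaces, $UV$ is the span of the products $fg$
with $f\in U$ and $g\in V$, and $\supp V$ is the set of points where some element
of $V$ does not vanish. We put
$$H=\Big\{f\in\Omega^S\ :\ \sum_{x\in S}f(x)=0\Big\}\;.$$
The digits of an integer $a\geq0$ in base $p$ are $a^{(0)},a^{(1)},\ldots$, and
$a\preceq e$ means that $a^{(i)}\leq e^{(i)}$ for all $i$. By Lucas' theorem,
this is equivalent to $\binom ea\not\equiv0\pmod p$. We write
$[q]=\{0,\ldots,q-1\}$, and call $\Delta\subset[q]$ a \emph{down-set} if
$e\in\Delta$ and $a\preceq e$ imply $a\in\Delta$. We use the convention $0^0=1$.

\section{An inequality for products of subspaces}
\label{sec:density}

Let $S$ be a finite nonempty set. We define the \emph{density} of a nonzero
subspace $V$ of $\Omega^S$ by
$$\rho(V)=\max\left\{\frac{\dim X}{|\supp X|}\ :\ X\mbox{ a nonzero subspace of }V\right\}\;.$$
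It belongs to $(0,1]$ and it increases with $V$. This section describes how
$\rho$ grows under multiplication by another subspace.

\subsection*{\em Two complementary factors}

\begin{prop}
\label{proptwo}
Let $U$ and $U'$ be subspaces of $\Omega^S$, both containing the constant
functions, such that $UU'=\Omega^S$. Then every nonzero subspace $V$ satisfies
$$\rho(VU)\,\rho(VU')\geq\rho(V)\;.$$
\end{prop}

\begin{rem}
Equality holds when $S$ is an $r\times r$ grid, $V$ consists of the constants,
and $U$ and $U'$ consist of the functions of the first and of the second
coordinate. The maximum in the definition of $\rho$ is needed. Indeed, add $r$
new points to the grid, and allow arbitrary values on them in $V$, $U$ and $U'$.
For $r\geq2$, the inequality with $\dim(\cdot)/|S|$ in place of $\rho$ then fails.
\end{rem}

The proof uses the linear form of Petridis' lemma \cite{Pet,Lec}.

\begin{lemm}
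\label{lempetridis}
Let $X\neq\{0\}$, $U$ and $Z$ be subspaces of $\Omega^S$, and let
$\kappa=\dim(XU)/\dim X$. Suppose that $Z$ is spanned by functions which vanish
nowhere, and that $\dim(X'U)\geq\kappa\dim X'$ for every subspace $X'$ of $X$.
Then
$$\dim(XUZ)\leq\kappa\dim(XZ)\;.$$
\end{lemm}

\begin{proof}
Let $g_1,\ldots,g_r$ be nowhere vanishing functions which span $Z$. Put
$Z_0=\{0\}$, $Z_i=\spn(g_1,\ldots,g_i)$ and
$$X_i=\{f\in X\ :\ g_if\in XZ_{i-1}\}\;.$$
Multiplication by $g_i$ preserves dimensions. Since $XZ_i=XZ_{i-1}+g_iX$ and
$XZ_{i-1}\cap g_iX=g_iX_i$, we have
$$\dim(XZ_i)-\dim(XZ_{i-1})=\dim X-\dim X_i\;.$$
Similarly $XUZ_i=XUZ_{i-1}+g_iXU$, and both terms of this sum contain $g_iX_iU$.
Hence
$$\dim(XUZ_i)-\dim(XUZ_{i-1})\leq\dim(XU)-\dim(X_iU)\leq\kappa(\dim X-\dim X_i)\;.$$
It remains to sum over $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proptwo}]
Choose $Y\subset V$ with $\dim Y=\rho(V)|\supp Y|$ and $Y\neq\{0\}$. Among the
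nonzero subspaces of $Y$, let $X$ minimize the ratio $\dim(XU)/\dim X$, and call
the minimum $\kappa$. Since $1\in U$, the support of $YU$ is that of $Y$.
Therefore
\begin{equation}
\label{eqfirst}
\rho(VU)\geq\frac{\dim(YU)}{|\supp Y|}\geq\frac{\kappa\dim Y}{|\supp Y|}=\kappa\,\rho(V)\;.
\end{equation}
The field $\Omega$ is infinite, so every $g\in U'$ becomes nowhere vanishing
after a suitable constant is added to it. Thus $U'$ is spanned by nowhere
vanishing functions, and Lemma \ref{lempetridis} applies with $Z=U'$. The space
$XUU'=X\Omega^S$ consists of all the functions supported in $\supp X$, whence
$$|\supp X|\leq\kappa\dim(XU')\;.$$
As $XU'$ is a subspace of $VU'$ with support $\supp X$, we get
$\rho(VU')\geq1/\kappa$. Multiplying by (\ref{eqfirst}) ends the proof.
\end{proof}

\subsection*{\em A random factor}

For a function $z:S\to\Omega$ and an integer $e\geq0$, let
$$U_e(z)=\spn\{z^a\ :\ a\preceq e\}\subset\Omega^S\;.$$
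This space contains the constants. For $\alpha>0$, we set
$$\theta(\alpha)=\frac1p\sum_{j=1}^p\Big(\frac jp\Big)^{\alpha}\;.$$
By Jensen's inequality, and since
$\frac1p\sum_{j=1}^p\log(j/p)\geq\int_0^1\log u\,du=-1$,
\begin{equation}
\label{eqtheta}
\theta(\alpha)\geq \exp(-\alpha)\;.
\end{equation}

\begin{prop}
\label{proprandom}
Let $b\geq1$ and $q=p^b\geq|S|$. Let $z:S\to\Omega$ be injective, and let $e$ be
uniform on $[q]$. For every nonzero subspace $V$ of $\Omega^S$ and every
$\alpha>0$,
\begin{description}
\item[(i)] $\EE\big[\rho(VU_e(z))^\alpha\big]\geq\rho(V)^{\alpha/2}$,
\item[(ii)] $\EE\big[\rho(VU_e(z))^\alpha\big]\geq\theta(\alpha)^b$,
\item[(iii)] $\PP\big(VU_e(z)\not\subset H\big)\geq\rho(V)$.
\end{description}
\end{prop}

For the last two assertions we need Harris' inequality \cite{Har,FKG}: under a
product probability measure on a finite product of finite totally ordered sets,
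two decreasing events $A$ and $B$ satisfy $\PP(A\cap B)\geq\PP(A)\PP(B)$.

\begin{lemm}
\label{lemharris}
With $q$ and $z$ as in Proposition \ref{proprandom}, let $T$ be a nonempty subset
of $S$ and let $\Delta\subset[q]$ be a down-set. Then the restrictions to $T$ of
the functions $z^a$, $a\in\Delta$, span a space of dimension at least
$|T|\,|\Delta|/q$.
\end{lemm}

\begin{proof}
Let $I=\{0,\ldots,|T|-1\}\subset[q]$. This is a down-set, because $a\preceq e$
implies $a\leq e$. The $b$ digits of a uniform element of $[q]$ are independent,
so Harris' inequality gives $|\Delta\cap I|\geq|\Delta|\,|T|/q$. Since $z$ is
injective, the functions $z^a$, $a\in I$, are linearly independent on $T$: their
values form a Vandermonde matrix.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proprandom}]
We write $U_e$ for $U_e(z)$.

(i) The integer $\bar e=q-1-e$ is also uniform on $[q]$, and its digits are
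$p-1-e^{(i)}$ for $i<b$. Splitting each digit, we can write any $a\in[q]$ as
$a'+a''$ with $a'\preceq e$ and $a''\preceq\bar e$. So $U_eU_{\bar e}$ contains
$1,z,\ldots,z^{q-1}$, and these functions span $\Omega^S$. By the inequality of
arithmetic and geometric means and Proposition \ref{proptwo},
$$\frac{\rho(VU_e)^\alpha+\rho(VU_{\bar e})^\alpha}{2}
\geq\big(\rho(VU_e)\,\rho(VU_{\bar e})\big)^{\alpha/2}\geq\rho(V)^{\alpha/2}\;.$$
Taking expectations gives (i).

(ii) Pick a nonzero $w\in V$, with support $T$. The space $wU_e$ has support $T$,
and its dimension is that of the restriction of $U_e$ to $T$. Lemma
\ref{lemharris}, applied to $\Delta=\{a:a\preceq e\}$, yields
$$\rho(VU_e)\geq\frac{|\Delta|}{q}=\prod_{i=0}^{b-1}\frac{e^{(i)}+1}{p}\;.$$
The digits being independent and uniform, (ii) follows.

(iii) Choose a nonzero $Y\subset V$, with support $T$, such that
$\dim Y=\rho(V)|T|$. The set
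$$\Delta=\{a\in[q]\ :\ VU_a\subset H\}$$
is a down-set, since $a'\preceq a$ implies $U_{a'}\subset U_a$. If $a\in\Delta$,
then $\sum_{x\in T}f(x)z(x)^a=0$ for every $f\in Y$. The restrictions to $T$ of
the functions $z^a$, $a\in\Delta$, therefore lie in the orthogonal of $Y$ in
$\Omega^T$, which has dimension $|T|-\dim Y$. By Lemma \ref{lemharris},
$$\frac{|T|\,|\Delta|}{q}\leq|T|-\dim Y\;,$$
that is, $\PP(e\in\Delta)\leq1-\rho(V)$.
\end{proof}

\section{Extension to several factors}
\label{sec:several}

Proposition \ref{proprandom} assumes nothing about the position of $V$ with
respect to $z$. It can therefore be iterated with a different function $z$ at
each step.

\begin{prop}
\label{propseveral}
Let $b,k\geq1$ and $q=p^b\geq|S|$. Let $z_1,\ldots,z_k$ be injective functions
from $S$ to $\Omega$, and let $e_1,\ldots,e_k$ be independent and uniform on
$[q]$. For a nonzero subspace $V$ of $\Omega^S$, put
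$$\pi=\PP\big(V\,U_{e_1}(z_1)\cdots U_{e_k}(z_k)\not\subset H\big)\;.$$
Then $\pi\geq\rho(V)^{2^{1-k}}$. If $k\geq2$, then also
$\pi\geq\theta(2^{2-k})^b$.
\end{prop}

\begin{proof}
Let $V_0=V$ and $V_j=V_{j-1}U_{e_j}(z_j)$. These spaces are nonzero, and
$V_{j-1}$ is independent of $e_j$. Conditioning on $e_1,\ldots,e_{k-1}$ and using
Proposition \ref{proprandom} (iii), we obtain $\pi\geq\EE[\rho(V_{k-1})]$. In the
same way, Proposition \ref{proprandom} (i) gives
$\EE[\rho(V_j)^\alpha]\geq\EE[\rho(V_{j-1})^{\alpha/2}]$ for all $j\geq1$ and
$\alpha>0$. Consequently
$$\pi\geq\EE\big[\rho(V_j)^{2^{j+1-k}}\big]\qquad\mbox{for }0\leq j\leq k-1\;.$$
The choice $j=0$ is the first bound. The second one follows from the choice $j=1$
and Proposition \ref{proprandom} (ii).
\end{proof}

\begin{exem}[Powers of the Frobenius map]
Let $K\subset\Omega$ be the field with $n=p^m$ elements, let $S\subset K$, and
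denote by $x$ the inclusion of $S$ in $\Omega$. All the functions $x^{p^i}$ are
injective. So any $b$ consecutive digits of an exponent provide a factor to which
the preceding results apply.
\end{exem}

\begin{coro}[Power sums]
\label{coropower}
Let $b,k\geq1$ satisfy $kb\leq m$, and let $S\subset K$ have at most $p^b$
elements. Let $V$ be a nonzero subspace of $\Omega^S$, and let $e$ be uniform on
$[n]$. The event
$$\Big\{\ \exists f\in V,\ \exists a\preceq e\ :\ \sum_{x\in S}f(x)x^a\neq0\ \Big\}$$
has probability at least $\rho(V)^{2^{1-k}}$. If $k\geq2$, it also has
probability at least $\theta(2^{2-k})^b$.
\end{coro}

\begin{proof}
Put $q=p^b$ and write $e=e_1+e_2q+\cdots+e_kq^{k-1}+e'q^k$ with
$e_1,\ldots,e_k\in[q]$ and $e'\geq0$. The $e_j$ are independent and uniform. Let
$z_j=x^{q^{j-1}}$. If $a_j\preceq e_j$ for each $j$, then
$a=\sum_ja_jq^{j-1}$ satisfies $a\preceq e$, and $\prod_jz_j^{a_j}=x^a$. Hence
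$$U_{e_1}(z_1)\cdots U_{e_k}(z_k)\subset U_e(x)\;.$$
The event in the statement is $\{VU_e(x)\not\subset H\}$, so its probability is
at least the number $\pi$ of Proposition \ref{propseveral}.
\end{proof}

\begin{exem}[A subfield]
To see how much is lost in Corollary \ref{coropower}, take $n=q^k$, $S=\FF_q$,
and let $V$ consist of the constants. The sum $\sum_{t\in\FF_q}t^a$ is nonzero
exactly when $a$ is a positive multiple of $q-1$. The probability in Corollary
\ref{coropower} is therefore equal to
$$\pi_{b,k}=\PP\big(\mbox{some }a\preceq e\mbox{ is a positive multiple of }q-1\big)\;.$$
Part (i) of the next lemma is the classical count behind the $p$-rank of the
Desarguesian plane (see Smith \cite{Smi}). Part (ii) is the argument by which Guo,
Kopparty and Sudan \cite{GKS} estimate the rate of lifted codes.
\end{exem}

\begin{lemm}
\label{lemsubfield}
Let $q=p^b$ and $k\geq2$, and put $\ell=\lceil\log_pk\rceil$. Then
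\begin{description}
\item[(i)] $\pi_{b,2}=\big(\frac{p+1}{2p}\big)^b=\theta(1)^b$,
\item[(ii)] $\pi_{b,k}\leq\big(1-(pk)^{-k}\big)^{\lfloor b/\ell\rfloor}$.
\end{description}
\end{lemm}

\begin{proof}
Write $e=\sum_{j=1}^ke_jq^{j-1}$ and $a=\sum_{j=1}^ka_jq^{j-1}$, with
$e_j,a_j\in[q]$. Then $a\preceq e$ means that $a_j\preceq e_j$ for all $j$, and
$a\equiv\sum_ja_j$ modulo $q-1$.

(i) The integer $a$ is a positive multiple of $q-1$ if and only if $a_1+a_2$
equals $q-1$ or $2(q-1)$. In the first case $a_1^{(i)}+a_2^{(i)}=p-1$ for all
$i<b$, and in the second case all these digits equal $p-1$. So a suitable
$a\preceq e$ exists if and only if $e_1^{(i)}+e_2^{(i)}\geq p-1$ for all $i<b$.
For each $i$, this has probability $(p+1)/(2p)$.

(ii) Suppose that, for some $0\leq r\leq b-\ell$, the digits of all the $e_j$
vanish at positions $r,\ldots,r+\ell-1$. Let $a\preceq e$, and let $a_j'$ be
obtained by shifting the $b$ digits of $a_j$ cyclically, so that these positions
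become the $\ell$ highest ones. Then $a_j'\equiv p^{b-r-\ell}a_j$ modulo $q-1$.
Since $2\leq k\leq p^\ell$,
$$0\leq\sum_{j=1}^ka_j'\leq k(p^{b-\ell}-1)\leq q-p^\ell<q-1\;.$$
If $a$ is a multiple of $q-1$, so is $\sum_ja'_j$, and thus $a=0$. Now there are
$\lfloor b/\ell\rfloor$ disjoint intervals of $\ell$ positions. On each of them,
independently, all the $e_j$ vanish with probability
$p^{-k\ell}\geq(pk)^{-k}$.
\end{proof}

\section{Application to affine-invariant codes}
\label{sec:codes}

It remains to express the rate of a code as a probability of the kind estimated
in Corollary \ref{coropower}. In this section $K$ is the field with $n=p^m$
elements, $F$ is a field of characteristic $p$, and $\Omega$ is chosen to contain
both.

\begin{defi}
A subspace $C$ of $F^K$ is an \emph{affine-invariant code} if, for all $f\in C$,
$\lambda\in K^*$ and $\mu\in K$, the function $x\mapsto f(\lambda x+\mu)$ belongs
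to $C$. Its \emph{rate} is $\dim C/n$. When $C\neq\{0\}$, its \emph{minimum
distance} is the least size of the support of a nonzero element of $C$. Its
\emph{dual} $C^\perp$ is its orthogonal for the form $\sum_{x\in K}f(x)g(x)$.
\end{defi}

The dual of an affine-invariant code is affine-invariant. A code on $\FF_q^k$
which is invariant under the full affine group of $\FF_q^k$ is a special case,
as one sees by identifying $\FF_q^k$ with $\FF_{q^k}$. Passing from a subspace of
$F^K$ to its span in $\Omega^K$ preserves its dimension, its support and its
invariance. Over $\Omega$, the monomials $x^e$, $e\in[n]$, form a basis of the
functions on $K$, and one has the following description, due to Kasami, Lin and
Peterson \cite{KLP}.

\begin{lemm}
\label{lemmonomial}
Every affine-invariant code $B\subset\Omega^K$ is the span of the monomials
$x^e$, $e\in D$, for some down-set $D\subset[n]$.
\end{lemm}

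\begin{proof}
The group $K^*$ is cyclic of order prime to $p$, so $B$ is the sum of its
intersections with the eigenspaces of $K^*$ in $\Omega^K$. These eigenspaces are
the lines spanned by $x^e$, $1\leq e\leq n-2$, and the plane spanned by $1$ and
$x^{n-1}$. Suppose that $B$ contains $f=c_0+c_1x^{n-1}$ with $c_1\neq0$. Writing
$\delta_\mu$ for the indicator function of $\mu$, we have
$f(x)-f(x-\mu)=c_1(\delta_\mu-\delta_0)(x)$. So $B$ contains all the functions of
sum zero. In particular it contains $1$, hence also $x^{n-1}$. In all cases, $B$
is spanned by the monomials it contains.

Let $D$ be the set of their exponents, and let $e\in D$. Then
$(x+1)^e=\sum_a\binom eax^a$ belongs to $B$, and so does every monomial which
appears in it with a nonzero coefficient. By Lucas' theorem, $a\in D$ whenever
$a\preceq e$.
\end{proof}

We come to the main theorem.

\begin{theo}
\label{theomain}
Let $C\subset F^K$ be a nonzero affine-invariant code of length $n=p^m$, with
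rate $R$ and minimum distance $d$. In (i) and (ii), $b$ and $k$ are positive
integers such that $kb\leq m$.
\begin{description}
\item[(i)] Every subspace $W$ of $C$ with $|\supp W|\leq p^b$ satisfies
$$\dim W\leq R^{\,2^{k-1}}\,|\supp W|\;.$$
\item[(ii)] If $d\leq p^b$ and $k\geq2$, then
$$R\geq\theta(2^{2-k})^b\geq\exp\big(-2^{2-k}\,b\big)\;.$$
\item[(iii)] If $R\leq1-\eps$ with $\eps>0$, then
$$d\geq p^{-1}\,n^{1/\log_2(8m/\eps)}\;.$$
\end{description}
In particular, for fixed $\eps$, one has $d\geq n^{(1-o(1))/\log_2m}$ as $m$ tends
to infinity, uniformly in $p$, $F$ and $C$.
\end{theo}

\begin{proof}
Let $B$ be the orthogonal of $C$ in $\Omega^K$. It is affine-invariant, of
dimension $n-\dim C$. Let $D$ be the down-set given by Lemma \ref{lemmonomial},
and let $e$ be uniform on $[n]$. Then
\begin{equation}
\label{eqrate}
R=\PP(e\notin D)\;.
\end{equation}
Let $W$ be a nonzero subspace of $C$ whose support $S$ has at most $p^b$
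elements, and let $V\subset\Omega^S$ be the span over $\Omega$ of the restrictions
to $S$ of the elements of $W$. If $e\in D$, then $x^a\in B$ for all $a\preceq e$,
so that $\sum_{x\in S}f(x)x^a=0$ for all $f\in V$. The event of Corollary
\ref{coropower} is thus contained in $\{e\notin D\}$. By (\ref{eqrate}),
$$R\geq\rho(V)^{2^{1-k}}\geq\Big(\frac{\dim W}{|S|}\Big)^{2^{1-k}}\;,$$
which proves (i). If $d\leq p^b$ and $k\geq2$, we take for $W$ the line spanned by
a word of minimum weight. The second bound of Corollary \ref{coropower} gives
$R\geq\theta(2^{2-k})^b$, and (\ref{eqtheta}) completes the proof of (ii).

For (iii), let $b$ be the least positive integer such that $d\leq p^b$. Then
$b\leq m$ and $d\geq p^{b-1}$. Put $k=\lfloor m/b\rfloor$. If $k\geq2$, assertion
(ii) gives $1-\eps\geq1-2^{2-k}b$, whence
$$2^k\leq\frac{4b}{\eps}\leq\frac{4m}{\eps}\;.$$
The inequality $2^k\leq4m/\eps$ also holds if $k=1$. Therefore
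\begin{equation}
\label{eqb}
\frac mb<k+1\leq\log_2\frac{8m}{\eps}\;,
\end{equation}
and (iii) follows from $d\geq p^{b-1}$. The last assertion follows because
$p^{-1}=n^{-1/m}$.
\end{proof}

\begin{rem}
The factor $p^{-1}$ matters only when $m$ is small, and it can be traded for a
factor $2$ in the exponent. Let $b$ be as in the proof of (iii). If $b\geq2$, then
$d\geq p^{b/2}$. If $b=1$, the functions $1,x,\ldots,x^{d-1}$ span all the
functions on the support of a word of minimum weight, so $e\notin D$ as soon as
$e^{(0)}\geq d-1$. Then (\ref{eqrate}) gives $d>\eps p$. With (\ref{eqb}), we find
that
$$d\geq\eps\,n^{1/(2\log_2(8m/\eps))}$$
for every prime power $n$.
\end{rem}

We now compare Theorem \ref{theomain} with the known constructions. For $q=p^b$
and $n=q^k$, let $L_{b,k}\subset F^K$ be the span of the indicator functions of
the lines $\lambda\FF_q+\mu$, where $\lambda\in K^*$ and $\mu\in K$. This code is
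affine-invariant and its minimum distance is at most $q$. Its dual is the lifted
parity check code of \cite{GKS}. From
$$\sum_{t\in\FF_q}(\lambda t+\mu)^e=\sum_{a\preceq e}\binom ea\lambda^a\mu^{e-a}\sum_{t\in\FF_q}t^a\;,$$
we see that $x^e$ is orthogonal to $L_{b,k}$ unless some $a\preceq e$ is a
positive multiple of $q-1$. Hence
\begin{equation}
\label{eqlines}
\dim L_{b,k}\leq\pi_{b,k}\,n\;.
\end{equation}

\begin{coro}[The least distance]
\label{corodistance}
Fix $p$, $F$ and $\eps\in(0,1)$. Let $d_m$ be the least minimum distance of a
nonzero affine-invariant code of length $n=p^m$ and rate at most $1-\eps$. Then
$$\frac{\log d_m}{\log n}\geq\frac{\log2-o(1)}{\log m}$$
as $m$ tends to infinity, while along an infinite sequence of values of $m$,
$$\frac{\log d_m}{\log n}\leq\frac{(1+o(1))\log\log m}{\log m}\;.$$
\end{coro}

\begin{proof}
The lower bound is part of Theorem \ref{theomain}. For the upper bound, let $k$
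tend to infinity and take $\ell=\lceil\log_pk\rceil$, $b=k\ell(pk)^k$ and $m=kb$.
By (\ref{eqlines}) and Lemma \ref{lemsubfield} (ii), the rate of $L_{b,k}$ is at
most $\exp(-k)$, and its minimum distance is at most $n^{1/k}$. Since
$\log m=k\log k+O(k)$, we have $k\sim\log m/\log\log m$.
\end{proof}

\begin{coro}[Distance $\sqrt n$]
\label{coroplane}
Let $q=p^b$. The least dimension of a nonzero affine-invariant code of length
$q^2$ and minimum distance at most $q$ is
$$\binom{p+1}{2}^{b}\;.$$
It is attained by the code spanned by the lines of the affine plane over $\FF_q$.
\end{coro}

\begin{proof}
Theorem \ref{theomain} (ii) with $k=2$ shows that the dimension is at least
$q^2\theta(1)^b=\binom{p+1}2^b$. By (\ref{eqlines}) and Lemma \ref{lemsubfield}
(i), the dimension of $L_{b,2}$ does not exceed this number.
\end{proof}

\begin{rem}
Corollary \ref{coroplane} has two further readings. First, consider a nonempty
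family of $q$-subsets of $\FF_{q^2}$ which is stable under the maps
$x\mapsto\lambda x+\mu$. Its incidence matrix has $p$-rank at least that of the
affine plane. This is the inequality conjectured by Hamada \cite{Ham} for designs
with the parameters of the plane, here for designs with this symmetry and with any
number of blocks.

Second, a repair group of a coordinate is a set of other coordinates whose values
determine it on the code. If a coordinate of a linear code of length $n=q^2$ has
$q+1$ disjoint repair groups, one of them has at most $q-1$ elements, so the dual
code has a nonzero word of weight at most $q$. For an affine-invariant code, the
redundancy is then at least $\binom{p+1}2^b$, which is $n^{\log_43}$ when $p=2$.
The classical construction $L_{b,2}^\perp$, discussed from this point of view in
\cite{FGW}, is therefore optimal among affine-invariant codes.
\end{rem}

Our last statement concerns testing. Suppose that $F$ is finite. By an
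\emph{$r$-query tester} for $C$ we mean a randomized algorithm, possibly adaptive,
which reads at most $r$ coordinates of a word, accepts every word of $C$ with
probability one, and rejects at least one word with positive probability. Nothing
more is assumed about its soundness, or about the distance of $C$.

\begin{coro}[Local testing]
If an affine-invariant code of length $n=p^m$ and rate at least $\eps$ has an
$r$-query tester, then
$$r\geq p^{-1}\,n^{1/\log_2(8m/\eps)}\;.$$
\end{coro}

\begin{proof}
Consider a rejecting run which has positive probability, and let $T$ be the set of
coordinates that it reads. No word of $C$ takes on $T$ the values seen in this
run, since such a word would be rejected with positive probability. The projection
of $C$ to $F^T$ is therefore not onto, and $C^\perp$ contains a nonzero word
supported in $T$. The rate of $C^\perp$ is at most $1-\eps$, so Theorem
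\ref{theomain} (iii) applies to it.
\end{proof}

For fixed $p$, this excludes polylogarithmic query complexity, and even
$\exp((\log n)^c)$ queries for any $c<1$, as soon as the rate is at least an
inverse power of $\log n$. In the other direction, the codes $L_{b,k}^\perp$ are
testable with $q$ queries and soundness $\Omega(q^{-2})$ (see \cite{KS,GKS}), so
the upper bound of Corollary \ref{corodistance} is also achieved by testable codes
of rate tending to one.

\begin{rem}
The gap left in Corollary \ref{corodistance} has a simple origin. In Proposition
\ref{propseveral}, each block of digits is only shown to halve $\log(1/\rho)$ on
average, for a total factor $2^{-k}$. In a subfield, carries between different
blocks help, and the corresponding factor is $k^{-\Theta(k)}$. We do not know
whether every set $S$ benefits from this effect. If it does, the upper bound of
Corollary \ref{corodistance} gives the right order of the exponent.
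\end{rem}

\end{document}
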